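\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[height=9in,width=6.5in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}

\title{Return probabilities at all scales and the possible singularities\\ of the Green function on Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u_n$ be the return probability of simple random walk on a transient Cayley graph with spectral radius $\rho$. The sum $S_n=\sum_{k\le n}k\,u_{2k}\rho^{-2k}$ is comparable to the derivative of the Green function at distance $1/n$ from its singularity. We determine all its possible growth rates: a sequence $s_n$ is comparable to $S_n$ for some such graph if and only if $s_n$ is almost increasing and $s_n/\sqrt n$ is almost decreasing. Necessity is a universal inequality between two arbitrary time scales. It implies that $n^{3/2}u_{2n}\rho^{-2n}$ either tends to zero or stays between two positive constants. Sufficiency comes from Cayley graphs on which this last sequence follows a prescribed decreasing profile. As a consequence, we also determine up to constants all regularly varying sequences that occur as $u_{2n}\rho^{-2n}$.
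\end{abstract}

\section{Introduction and main results}

\subsection{The singularity of the Green function}

Run simple random walk on the Cayley graph of an infinite, finitely generated group. Let $u_n$ be the probability that the walk is at its starting point at time $n$. Let $\rho=\lim u_{2n}^{1/2n}$ be the spectral radius, and put $a_n=u_n/\rho^n$. For positive sequences, $f\preceq g$ means $f\le Cg$ for some constant $C$, and $f\asymp g$ means $f\preceq g\preceq f$. A positive sequence $(s_n)$ is \emph{almost decreasing} if there is $C$ such that $s_n\le Cs_m$ for all $m\le n$. It is \emph{almost increasing} if $(1/s_n)$ is almost decreasing.

A theorem of Guivarc'h \cite{Gui} gives $\sum a_n<\infty$ for transient walks; see \cite[Theorem 7.8]{Woess}. Tang \cite{Tang} asks what else can be said about $a_n$ on a transient transitive graph. He records the folklore conjecture that $a_n\preceq n^{-3/2}$, and proves it for graphs with a closed, transitive, amenable and nonunimodular group of automorphisms. The exponent $3/2$ is attained on nonelementary hyperbolic groups \cite{GL,Gou}. Finitely supported walks on free products of lattices also show the exponents $d/2$ with $d\ge5$ \cite{Cart,CG}. At a phase transition they show the laws $n^{-5/3}$ and $n^{-3/2}(\log n)^{-1/2}$ \cite{DPT}.

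These results on hyperbolic groups and free products are obtained from the singularity of the Green function $\mathcal U(z)=\sum u_nz^n$ at $z=1/\rho$. Up to constants, the singularity is described by
\[
S_n:=\sum_{k=1}^n k\,a_{2k}\asymp \mathcal U'\big((1-\tfrac1n)/\rho\big),\qquad n\ge2.
\]
Our main result lists all the singularities that occur.

\begin{theorem}\label{thm:main}
For a positive sequence $(s_n)$ the following are equivalent.
\begin{enumerate}
\item[(i)] There is a transient Cayley graph with $S_n\asymp s_n$.
\item[(ii)] The sequence $s_n$ is almost increasing, and $s_n/\sqrt n$ is almost decreasing.
\end{enumerate}
\end{theorem}

The harder implication is (i)$\Rightarrow$(ii). We state it separately, since it holds for more general walks.

\begin{theorem}\label{thm:scales}
For simple random walk on a transient Cayley graph there is $C<\infty$ such that
\begin{equation}\label{eq:scales}
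\frac1{\sqrt n}\sum_{k=1}^n k\,a_{2k}\le \frac C{\sqrt m}\sum_{k=1}^m k\,a_{2k}\qquad\text{for all }1\le m\le n.
\end{equation}
The same holds for the random walk driven by any symmetric probability measure whose support generates a countable nonamenable group.
\end{theorem}

The case $m=1$ amounts to the bound $a_n\preceq n^{-3/2}$. The content of the theorem is that every later time can serve as the reference scale. If the return probabilities have been small up to time $m$, then the constant in the $n^{-3/2}$ bound is improved for ever.

\begin{corollary}\label{cor:dich}
In the setting of Theorem \ref{thm:scales}, one has $n^{3/2}a_{2n}\preceq\min_{m\le n}S_m/\sqrt m$. Moreover, either $a_{2n}\asymp n^{-3/2}$ or $a_n=o(n^{-3/2})$.
\end{corollary}

\subsection{Prescribing the return probability}

The implication (ii)$\Rightarrow$(i) rests on a construction that controls $a_n$ itself. The spectral theorem shows that $(a_{2n})$ is always nonincreasing and log-convex, so it is natural to prescribe a profile with these properties.

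\begin{theorem}\label{thm:real}
Let $\phi:[0,\infty)\to(0,\infty)$ be nonincreasing and log-convex, with $\phi(x)\succeq\exp(-x^\beta)$ for some $0<\beta<1/2$. Then there are a nonamenable Cayley graph and constants $c,C>0$ such that
\[
c\,\phi(Cn)\le n^{3/2}a_{2n}\le C\phi(cn)\qquad\text{for all }n\ge1.
\]
\end{theorem}

For amenable groups, Brieussel and Zheng \cite{BZ} realize every regular function between $n^{1/3}$ and $n$ as $-\log u_{2n}$, up to constants. Theorem \ref{thm:real} reaches the slower rates, such as $n^{-\log n}$ and $\exp(-n^\beta)$ for small $\beta$. Together with Theorem \ref{thm:scales} it settles the regularly varying case.

\begin{corollary}\label{cor:rv}
\begin{enumerate}
\item[(i)] If $\phi:[0,\infty)\to(0,\infty)$ is nonincreasing and $\phi(2x)\succeq\phi(x)$, then $a_{2n}\asymp n^{-3/2}\phi(n)$ on some nonamenable Cayley graph.
\item[(ii)] A regularly varying sequence $\psi$ satisfies $\psi(n)\asymp a_{2n}$ on some transient Cayley graph if and only if $n^{3/2}\psi(n)$ is almost decreasing.
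\end{enumerate}
\end{corollary}

For example, the sequence $n^{-3/2}\exp\big(-\sqrt{\log n}\,\sin^2(\log\log n)\big)$ is regularly varying and at most $n^{-3/2}$. It nevertheless occurs on no Cayley graph.

\subsection{Organization of the paper and ideas of proof}

Theorem \ref{thm:scales} is proved in Section \ref{sec:scales} and Theorem \ref{thm:real} in Section \ref{sec:real}. The two proofs are independent. The remaining statements are deduced in Section \ref{sec:cons}, and Section \ref{sec:disc} says what is left open.

On hyperbolic groups, Gou\"ezel and Lalley \cite{GL,Gou} obtain the square-root singularity from the relation $\mathcal U''\asymp(\mathcal U')^3$, which they prove with Ancona's inequalities. We prove a one-sided relation of this kind on every nonamenable group, with a constant that improves according to the behavior at an earlier scale (Proposition \ref{prop:tri}). In place of hyperbolicity we use that the entrywise square of a Green function is again a Green function. For matrices this fact is due to Chen \cite{Chen}; see also Dellacherie, Mart\'inez and San Mart\'in \cite{DMS}. The second derivative $\mathcal U''$ is a sum over triangles. We build triangles by attaching a third vertex to a short block of a path of the new walk. Different blocks may produce the same triangle, and the key step is a maximal inequality that controls this overcounting (Lemma \ref{lem:max}).

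For Theorem \ref{thm:real} we use central extensions of a lamplighter group. Such extensions go back to Hall \cite{Hall}, and were used to prescribe isoperimetric profiles in \cite{EZ}. We amalgamate several copies of one extension over the central subgroup. The usual decomposition of loops in a free product \cite[Section 9]{Woess} then gives the factor $n^{-3/2}$, and the central subgroup gives the factor $\phi$.

\section{Proof of Theorem \ref{thm:scales}}\label{sec:scales}

Until the last paragraph of this section, $\Gamma$ is a countable nonamenable group with identity $o$, and $\mu$ is a symmetric probability measure whose support generates $\Gamma$. The walk $(X_n)$ has kernel $P(x,y)=\mu(x^{-1}y)$. Constants $c,C>0$ depend only on $\mu$ and may change from line to line.

\subsection{The square of the Green function}

For $0<\eps\le1$ let $G=G_\eps=(\rho+\eps-P)^{-1}=\sum_n(\rho+\eps)^{-n-1}P^n$, and put
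\[
U=G(o,o),\qquad B=\sum_zG(o,z)^2,\qquad T=\sum_{y,z}G(o,y)G(y,z)G(z,o).
\]
These are finite, and $dU/d\eps=-B$, $dB/d\eps=-2T$. We have $U\ge1/2$, $B\ge1/4$, and $G\ge\frac13\Id$ as an operator on $\ell^2(\Gamma)$. Guivarc'h's theorem gives $U\le C$ uniformly in $\eps$.

For $A\subset\Gamma$ let $\tau_A\ge0$ be the hitting time of $A$, and set
\[
F_A(x,t)=\mathbb E_x\big[(\rho+\eps)^{-\tau_A};\,\tau_A<\infty,\ X_{\tau_A}=t\big],\qquad G_A(x,z)=\sum_tF_A(x,t)G(t,z).
\]
Thus $G_A(x,z)$ is the contribution to $G(x,z)$ of the paths that meet $A$. It is symmetric, it is at most $G(x,z)$, and it equals $G(x,z)$ when $x$ or $z$ lies in $A$.

Write $K(x,y)=G(x,y)^2$. The representation in (i) below is the infinite version of the theorem in \cite{Chen,DMS}. We give a proof because we also need (ii) and (iii).

\begin{lemma}\label{lem:square}
There are a symmetric, $\Gamma$-invariant kernel $Q\ge0$ and a number $q\in[1/6,C]$ with the following properties.
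\begin{enumerate}
\item[(i)] The rows of $Q$ sum to $1-q/B$, and $K=q\sum_{n\ge0}Q^n$.
\item[(ii)] The norm of $Q$ on $\ell^2(\Gamma)$ is at most $1-c$.
\item[(iii)] Let $(\xi_n)$ be the killed Markov chain with kernel $Q$, and $\sigma_A$ its hitting time of $A$. Then
\[
\mathbb E_o\big[K(\xi_{\sigma_A},z);\,\sigma_A<\infty\big]\le G(o,z)\,G_A(o,z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The rows of $K$ sum to $B$, so $K$ is bounded on $\ell^2$. The entrywise product of $G-\frac13\Id$ and $G$ is positive semidefinite, so $K\ge\frac U3\Id\ge\frac16\Id$. Hence $\langle\delta_o-b,K(\delta_o-b)\rangle$ has a minimizer $b$ in the cone $\{b\in\ell^2:b\ge0,\ b(o)=0\}$. It satisfies $Kb(x)\ge K(x,o)$ for $x\ne o$, with equality on $A=\operatorname{supp}b$.

Let $\psi(x)=Kb(x)^{1/2}$, the norm of $G(x,\cdot)$ in $\ell^2(b)$. On $A$ we have $G(x,\cdot)=\sum_tF_A(x,t)G(t,\cdot)$. Minkowski's inequality therefore gives, for every $x$,
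\[
\psi(x)\le\sum_{t\in A}F_A(x,t)\psi(t)=\sum_{t\in A}F_A(x,t)G(t,o)\le G(x,o).
\]
So $\psi=G(\cdot,o)$ off $o$, and $K(\delta_o-b)=q\delta_o$ with $q=U^2-\psi(o)^2\le C$. Also $q=\langle\delta_o-b,K(\delta_o-b)\rangle\ge1/6$. Put $Q(x,y)=b(x^{-1}y)$. By invariance $\Id-Q=qK^{-1}$, which is symmetric. Summing $Kb=K\delta_o-q\delta_o$ over $\Gamma$ gives $\sum b=1-q/B$. This proves (i). In particular $QK\le K$ entrywise.

For (ii), fix $s\ne o$. Take the $\ell^2(b)$ inner product of $(\rho+\eps)G(s,\cdot)=\sum_xP(s,x)G(x,\cdot)+\delta_s$ with $G(s,\cdot)$. By Cauchy--Schwarz,
\[
(\rho+\eps)\psi(s)^2\le\psi(s)P\psi(s)+b(s)U.
\]
Since $\psi=G(\cdot,o)$ off $o$, we have $P\psi(s)=(\rho+\eps)\psi(s)-\mu(s)(U-\psi(o))$. Now $\psi(s)\ge\mu(s)/4$ and $U-\psi(o)\ge q/(2U)$, so $b(s)\ge c\mu(s)^2$. Thus $b$ dominates a symmetric measure $b_0$ that does not depend on $\eps$ and whose support generates $\Gamma$. By Kesten's criterion, the convolution norm of $b_0$ is strictly less than its mass. This gives (ii).

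For (iii), let $f(x)=G_A(x,z)=\sum_tG(x,t)F_A(z,t)$. By Minkowski's inequality and $QK\le K$,
\[
Q(f^2)(x)^{1/2}\le\sum_tF_A(z,t)\,QK(x,t)^{1/2}\le f(x).
\]
So $f^2$ is $Q$-superharmonic, and it equals $K(\cdot,z)$ on $A$. By optional stopping, the expectation in (iii) is at most $f(o)^2\le G(o,z)f(o)$.
\end{proof}

\subsection{A maximal inequality}

Define a probability measure $\nu$ and a function $\iota$ by
\[
\nu(z)=\frac{K(o,z)}B,\qquad \iota(y,z)=\log\frac{K(o,z)}{K(y,z)}.
\]
If $\log K(\cdot,z)$ is viewed as a height, then $\iota(y,z)$ is the height lost in going from $o$ to $y$. Note that
\begin{equation}\label{eq:iota}
\nu(z)e^{-\iota(y,z)/2}=\frac{G(o,z)G(y,z)}B,\qquad\sum_z\nu(z)e^{-\iota(y,z)}=1.
\end{equation}

\begin{lemma}\label{lem:max}
Let $k\ge1$ and $\pi=Q^k(o,\cdot)$. Let $I\ge8$, and let $J$ be an interval of length $I/2$. Then
\[
16\,qk\,T\ge B^3\sum_{y,z}\frac{\pi(y)}{G(o,y)}\,\nu(z)e^{-\iota(y,z)/2}\,\mathbf 1_{\{\iota(y,z)\in J\}}\ \pi\{\iota(\cdot,z)\ge I\}.
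\]
\end{lemma}

\begin{proof}
A \emph{path} is a finite sequence $X=(X_0,\dots,X_n)$ in $\Gamma$. Its length is $|X|=n$ and its weight is $\wt(X)=\prod_iQ(X_{i-1},X_i)$. The paths from $a$ to $a'$ have total weight $K(a,a')/q$. Fix $z$, and put
\[
h=G(\cdot,z),\qquad H=\log h^2,\qquad\Theta(x,y)=\frac{h(x)h(y)}{G(x,y)}.
\]
Fix also a residue $j$ modulo $2k$. Call a pair of paths $(X,Y)$, ending at $x$ and $y$ respectively, \emph{good} if
\begin{enumerate}
\item[(a)] $|X|\equiv j\pmod{2k}$;
\item[(b)] $H(X_i)\le H(x)-I+1$ for all $i\le|X|-k$;
\item[(c)] $H(Y_i)\le H(y)+1$ for all $i$;
\item[(d)] $H(x)-H(y)\in J$.
\end{enumerate}

\emph{Step 1: good pairs do not cross.} Suppose that $(X,Y)$ and $(X',Y')$ are good, that $X$ is a proper initial segment of $X'$, and that $Y'$ is an initial segment of $Y$. By (a) and (b), $H(x)\le H(x')-I+1$. By (c), $H(y')\le H(y)+1$. Hence $H(x')-H(y')$ exceeds $H(x)-H(y)$ by at least $I-2>I/2$. This contradicts (d).

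\emph{Step 2: a weak-type bound.} Fix $a,a'\in\Gamma$ and $\lambda>0$. Consider the good pairs that start at $(a,a')$ and satisfy $\Theta(x,y)\ge\lambda$. Order them by taking initial segments in both coordinates, and let $\mathcal M$ be the set of minimal ones.

Since $Qh^2\le h^2$, the kernel $Q(x,y)h(y)^2/h(x)^2$ is sub-Markovian. Run two independent chains with this kernel from $a$ and $a'$. They begin with $X$ and $Y$ with probability
\[
\wt(X)\wt(Y)\frac{h(x)^2h(y)^2}{h(a)^2h(a')^2}.
\]
For distinct pairs in $\mathcal M$ these events are disjoint. Indeed, two pairs occurring together would be comparable or would cross, and both cases are excluded. Since $K(x,y)\le\lambda^{-2}h(x)^2h(y)^2$ for pairs in $\mathcal M$, we obtain
\begin{equation}\label{eq:weak}
\sum_{(X,Y)\in\mathcal M}\wt(X)\wt(Y)K(x,y)\le\lambda^{-2}h(a)^2h(a')^2.
\end{equation}

\emph{Step 3: marked paths.} Say that a path $\omega$ of length $n$ has a \emph{mark} at $s\le n-k$ if the pair formed by $(\omega_0,\dots,\omega_s)$ and $(\omega_n,\omega_{n-1},\dots,\omega_{s+k})$ is good. A path has at most one mark. Indeed, two marks $s<s'$ satisfy $s'\ge s+2k$. Then (b) gives $H(\omega_{s+k})\le H(\omega_{s'})-I+1$, while (c) gives $H(\omega_{s'})\le H(\omega_{s+k})+1$, which is impossible. Let $\Theta(\omega)=\Theta(\omega_s,\omega_{s+k})$ if $s$ is the mark, and $\Theta(\omega)=0$ if there is no mark.

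A path from $a$ to $a'$ with $\Theta(\omega)\ge\lambda$ consists of $X$, a path from $x$ to $y$, and the reversal of $Y$, for some $(X,Y)\in\mathcal M$. By \eqref{eq:weak}, such paths have total weight at most
\[
q^{-1}\min\big\{K(a,a'),\ \lambda^{-2}h(a)^2h(a')^2\big\}.
\]
Integrating over $\lambda$ gives
\begin{equation}\label{eq:strong}
\sum_{\omega:\,a\to a'}\wt(\omega)\Theta(\omega)\le\frac2q\,G(a,a')G(a,z)G(a',z).
\end{equation}

\emph{Step 4: summation.} Sum \eqref{eq:strong} over $a$, $a'$ and the $2k$ residues $j$. The right side becomes $4kT/q$. The left side becomes
\[
\sum_{x,y}Q^k(x,y)\,\Theta(x,y)\,\mathbf 1_{\{H(x)-H(y)\in J\}}\,\mathcal X(x)\,\mathcal Y(y).
\]
Here $\mathcal X(x)$ is the total weight of the paths that end at $x$ and satisfy (b), and $\mathcal Y(y)$ is the total weight of the paths that end at $y$ and satisfy (c).

By symmetry of $Q$ we may reverse these paths. The whole trajectory of $\xi$ until it is killed equals a given path $Y$ with probability $\wt(Y)q/B$. The process $h(\xi_n)^2$, set to zero after killing, is a nonnegative supermartingale. So $H(\xi_n)$ ever exceeds $H(\xi_0)+1$ with probability at most $1/e<1/2$. It follows that
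\[
\mathcal Y(y)\ge\frac B{2q},\qquad\mathcal X(x)\ge\frac B{2q}\sum_{x'}Q^k(x,x')\mathbf 1_{\{H(x)-H(x')\ge I\}}.
\]
Finally, by $\Gamma$-invariance, a sum over $x$ with $z$ fixed equals the sum over $z$ with $x=o$. Now \eqref{eq:iota} gives the lemma.
\end{proof}

\subsection{A lower bound on the triangle sum}

Fix $\eps_1\in(0,1]$, and let $G_1,U_1,B_1$ be the values of $G,U,B$ at $\eps_1$.

\begin{proposition}\label{prop:tri}
There are $c,C_0>0$, depending only on $\mu$, such that if $\eps<\eps_1$ and $B\ge C_0B_1$, then
\[
T\ge\frac{c\,B^3}{B_1\,(U-U_1)}.
\]
\end{proposition}

\begin{proof}
\emph{Choice of $k$.} Let $A_1=\{y:G_1(o,y)\ge G(o,y)/2\}$. By Lemma \ref{lem:square}(i),
\[
\sum_{k\ge0}Q^k(o,A_1)=q^{-1}\sum_{y\in A_1}G(o,y)^2\le24B_1.
\]
Recall that $B_1\ge1/4$. So if $M$ is a large constant, there is an integer $k\in[MB_1,2MB_1]$ such that $\pi=Q^k(o,\cdot)$ satisfies $\pi(A_1)\le0.01$. By Lemma \ref{lem:square}(ii), we may take $M$ so large that $2e^4\|Q\|^k\le0.01$. We then take $C_0$ so large that the total mass $(1-q/B)^k$ of $\pi$ is at least $0.99$.

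\emph{Choice of $I$.} For each $z$ let $I(z)$ be the largest real number $t$ with $\pi\{\iota(\cdot,z)\ge t\}\ge0.01$. Then $\pi\{\iota(\cdot,z)>I(z)\}\le0.01$, so $\sum_y\pi(y)e^{-\iota(y,z)/2}\ge\frac12e^{-I(z)/2}$. On the other hand, \eqref{eq:iota} and $\Gamma$-invariance give
\[
\sum_{y,z}\nu(z)\pi(y)e^{-\iota(y,z)/2}=B^{-1}\langle G\delta_o,Q^kG\delta_o\rangle\le\|Q\|^k.
\]
Hence $\nu\{z:I(z)<8\}\le0.01$.

Let $I$ be the first of the numbers $8,16,32,\dots$ for which the set $\cF_0=\{z:I\le I(z)<2I\}$ satisfies $\nu(\cF_0)\ge e^{-I}$. Such a number exists because $e^{-8}+e^{-16}+\cdots<0.01$. For the same reason, the set $\cF=\{z:I(z)\ge I\}$ satisfies $\nu(\cF^c)\le0.02$. Define
\[
\Xi(y)=\sum_{z\in\cF}\nu(z)e^{-\iota(y,z)/2}=\frac1B\sum_{z\in\cF}G(o,z)G(y,z).
\]
We show that for most $y$ this sum is carried by $|\iota|\le6I$ and is large.

\emph{The sum is carried by $|\iota|\le6I$.} Let $A_2$ be the set of $y$ such that $\iota(y,z)>2I$ on more than half of $\cF_0$, as measured by $\nu$. Each $z\in\cF_0$ has $\pi\{\iota(\cdot,z)>2I\}\le0.01$, so $\pi(A_2)\le0.02$. For $y\notin A_2$ we have $\Xi(y)\ge\frac12e^{-2I}$. The terms with $\iota(y,z)>6I$ contribute at most $e^{-3I}$ to $\Xi(y)$. By \eqref{eq:iota}, so do the terms with $\iota(y,z)<-6I$. Therefore
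\begin{equation}\label{eq:window}
\sum_{z\in\cF}\nu(z)e^{-\iota(y,z)/2}\mathbf 1_{\{|\iota(y,z)|\le6I\}}\ge\tfrac12\,\Xi(y)\qquad(y\notin A_2).
\end{equation}

\emph{The sum is large.} Put $v=G\delta_o-G_1\delta_o$, so that $v(o)=U-U_1$. Let
\[
A_3=\Big\{y:\Xi(y)\le\frac{v(y)}{10\,v(o)}\Big\}.
\]
The resolvent identity gives $v=(\eps_1-\eps)GG_1\delta_o$. So $v$ is a nonnegative combination of the functions $G(\cdot,z)$, and $\sum_tF_{A_3}(o,t)v(t)\le v(o)$. Sum Lemma \ref{lem:square}(iii) over $z$ and divide by $B$. This gives
\[
\pi(A_3)\le\mathbb P_o(\sigma_{A_3}<\infty)\le\frac1B\sum_zG(o,z)G_{A_3}(o,z)\le\nu(\cF^c)+\sum_tF_{A_3}(o,t)\,\Xi(t)\le0.12.
\]

\emph{Conclusion.} The complement of $A_1\cup A_2\cup A_3$ has $\pi$-measure at least $1/2$. On it, \eqref{eq:window} holds and
\[
\frac{\Xi(y)}{G(o,y)}\ge\frac1{20(U-U_1)}.
\]
For $z\in\cF$ we have $\pi\{\iota(\cdot,z)\ge I\}\ge0.01$. Cover $[-6I,6I]$ by $24$ intervals of length $I/2$, and add the corresponding inequalities of Lemma \ref{lem:max}. We obtain $qkT\ge cB^3/(U-U_1)$. Since $qk\le CB_1$, the proposition follows.
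\end{proof}

\subsection{Proof of Theorem \ref{thm:scales}}

Put $w=\int_0^{\eps_1}B(\eps)\,d\eps$. This is finite because $U$ is bounded, and $U-U_1\le w$. Since $B$ is decreasing, the set of $\eps$ with $B(\eps)\ge C_0B_1$ is empty or an interval with left endpoint $0$. On it, Proposition \ref{prop:tri} gives
\[
\frac d{d\eps}B^{-2}=\frac{4T}{B^3}\ge\frac c{B_1w},\qquad\text{and hence}\qquad B(\eps)^{-2}\ge\frac{c\,\eps}{B_1w}.
\]
Therefore $B(\eps)\le C_0B_1+C\sqrt{B_1w/\eps}$ for all $\eps\le\eps_1$. Integrating this bound gives $w\le C_0\eps_1B_1+C\sqrt{\eps_1B_1w}$, so $w\le C\eps_1B_1$. Substituting back,
\begin{equation}\label{eq:B}
\sqrt\eps\,B(\eps)\le C\sqrt{\eps_1}\,B(\eps_1)\qquad(0<\eps\le\eps_1\le1).
\end{equation}

It remains to pass to return probabilities. We have
\[
B(\eps)=(\rho+\eps)^{-2}\sum_j(j+1)\,a_j\,(1+\eps/\rho)^{-j}.
\]
By the spectral theorem, $a_j\le a_{2k}$ whenever $j\ge2k$. So for $\eps=1/n$, the terms with $j\le2n$ have sum comparable to $S_n$, and the other terms add at most $Cn^2a_{2n}\le CS_n$. Thus $B(1/n)\asymp S_n$, and \eqref{eq:B} is \eqref{eq:scales}. The same computation gives the relation between $S_n$ and $\mathcal U'$ stated in the introduction.

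Finally, consider a transient amenable Cayley graph, so that $\rho=1$. By the theorems of Gromov and Varopoulos \cite[Sections 5 and 14]{Woess}, either $u_{2n}\asymp n^{-d/2}$ with $d\in\{3,4\}$, or $u_n\preceq n^{-5/2}$. So $S_n$ is comparable to $\sqrt n$, to $\log(n+1)$ or to $1$, and \eqref{eq:scales} holds. \qed

\section{Proof of Theorem \ref{thm:real}}\label{sec:real}

\subsection{Loops in a lamplighter group}

Fix a large integer $D$. Let $W=\langle t_1,\dots,t_D\mid t_i^2\rangle$, whose Cayley graph is the $D$-regular tree, and write $e$ for its identity. Let $V=\bigoplus_W\mathbb F_2$. The lamplighter group $L=V\rtimes W$ is generated by the $t_i$ and the involution $\mathsf a$ that switches the lamp at $e$.

A \emph{loop} is a word in these $D+1$ letters that equals the identity in $L$. Every loop has even length. A nonempty loop is \emph{primitive} if no proper nonempty initial segment is a loop. Let $\mathcal P$ be the set of primitive loops.

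The projection of a word to $W$ moves on the tree and stays put at each letter $\mathsf a$. Let $\mathsf M$ be the adjacency operator of the tree plus the identity. Then $\|\mathsf M\|\le3\sqrt D$, so there are at most $(3\sqrt D)^\ell$ loops of length $\ell$. Define $y_*>0$ by
\begin{equation}\label{eq:crit}
81\sum_{\gamma\in\mathcal P}(|\gamma|-1)\,y_*^{|\gamma|}=1.
\end{equation}
At $y=1/(30\sqrt D)$ the left side is at most $81\sum_{\ell\ge2}(\ell-1)10^{-\ell}=1$. At $y=1/(9\sqrt D)$ it is finite, and the loops of length two alone make it larger than $1$. So $y_*$ exists and $1/(30\sqrt D)\le y_*\le1/(9\sqrt D)$.

Let $\cR\subset W$ consist of the reduced words that begin with $t_1$ and end with $t_2$, and let $\cR_r$ consist of those of length $r$. If $g\in\cR$ then $g^{-1}\notin\cR$. For a loop $\gamma$, let $x_1,x_2,\dots\in W$ be the successive positions at which the letter $\mathsf a$ is read, and put
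\[
n_g(\gamma)=\#\{i<j:\ x_i^{-1}x_j=g\},\qquad g\in\cR.
\]
The loop $\gamma_g=(\mathsf ag\mathsf ag^{-1})^2$ is primitive, and $n_{g'}(\gamma_g)$ is odd only for $g'=g$.

\begin{lemma}\label{lem:weights}
Let $\eta>0$. If $D$ is large enough, then for all large $r$ and all $g\in\cR_r$,
\[
D^{(1-\eta)r}\le|\cR_r|\le D^r,\qquad y_*^{|\gamma_g|}\ge D^{-(2+\eta)r},\qquad\sum_{\gamma:\ n_g(\gamma)\text{ odd}}y_*^{|\gamma|}\le D^{-(2-\eta)r}.
\]
\end{lemma}

\begin{proof}
The first two statements follow from $|\cR_r|\ge(D-3)^{r-2}$ and $|\gamma_g|=4r+4$.

Suppose that $n_g(\gamma)$ is odd. Then for some $x$ the number of pairs $i<j$ with $(x_i,x_j)=(x,xg)$ is odd. Each of $x$ and $xg$ occurs an even number of times in $(x_i)$. If the occurrences of one of them were consecutive among the occurrences of both, the number of pairs would be even. So the projection of $\gamma$ visits $x,xg,x,xg$ in this order, or $xg,x,xg,x$ in this order.

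Let $\mathsf G=(\Id-y_*\mathsf M)^{-1}$, which has norm at most $3/2$. The sum in question is at most
\[
2\,\mathsf G(e,g)^3\sum_x\mathsf G(e,x)\mathsf G(xg,e)=2\,\mathsf G(e,g)^3\,\mathsf G^2(e,g),
\]
where $\mathsf G^2$ is the operator square. The functions $\mathsf G(e,\cdot)$ and $\mathsf G^2(e,\cdot)$ are radial and have $\ell^2$ norm at most $3$. So both are at most $3(D-1)^{-r/2}$ at $g$, and the last statement follows.
\end{proof}

\subsection{The graphs and their return probabilities}

Let $Z$ be a countable vector space over $\mathbb F_2$. Let $\zeta:\cR\to Z$ be any map, extended by zero to $W$. The bilinear map
\[
[v,v']=\sum_{x,x'}v(x)v'(x')\zeta(x^{-1}x')
\]
on $V$ is $W$-invariant. Hence $\widetilde L=Z\times V\times W$ is a group under
\[
(\mathsf z,v,x)(\mathsf z',v',x')=(\mathsf z+\mathsf z'+[v,xv'],\ v+xv',\ xx').
\]
It is a central extension of $L$ by $Z$. Lift the generators of $L$ with first coordinate $0$. The lifts are involutions, and a loop $\gamma$ evaluates in $\widetilde L$ to
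\[
\operatorname{hol}(\gamma)=\sum_{g\in\cR}n_g(\gamma)\zeta(g)\in Z.
\]

Let $\widetilde\Gamma$ be the free product of $82$ copies of $\widetilde L$ amalgamated over $Z$. Our graph is the Cayley graph of the subgroup generated by the $82(D+1)$ lifted generators. This subgroup maps onto the free product $\widetilde\Gamma/Z=L^{*82}$, so it is nonamenable.

Let $d\chi$ be the Haar probability measure on the group of characters $\chi:Z\to\{\pm1\}$. Put
\[
\delta(\chi)=\sum_{\gamma\in\mathcal P:\ \chi(\operatorname{hol}\gamma)=-1}y_*^{|\gamma|}.
\]

\begin{proposition}\label{prop:transfer}
There are $c,C,\delta_0,\rho_*>0$, depending only on $D$, such that if $\sup\delta\le\delta_0$, then for all even $n\ge2$,
\[
c\,n^{-3/2}\int e^{-Cn\delta(\chi)}d\chi\le\frac{u_n}{\rho_*^n}\le C\,n^{-3/2}\int e^{-cn\delta(\chi)}d\chi.
\]
\end{proposition}

\begin{proof}
Consider the words of length $n$ that are trivial in $L^{*82}$. Each takes a value in $Z$. Let $N_n(\chi)$ be the sum of $\chi$ over these values. Then $u_n=(82(D+1))^{-n}\int N_n(\chi)\,d\chi$.

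\emph{An exact formula.} Put $F_\chi(y)=\sum_{\gamma\in\mathcal P}\chi(\operatorname{hol}\gamma)y^{|\gamma|}$ and $\varphi_\chi=1+81F_\chi$. Let $E(z)$ be the analogous series for the primitive loops of $L^{*82}$ that start in the first copy. Such a loop is obtained in a unique way from a loop $\gamma\in\mathcal P$. At each of the $|\gamma|-1$ intermediate times, one inserts a finite sequence of primitive loops that start in the other $81$ copies. The values in $Z$ add, since $Z$ is central. With $y=z/(1-81E(z))$ this says that $E(z)=(z/y)F_\chi(y)$. Hence, as formal power series,
\[
y=z\varphi_\chi(y),\qquad\sum_nN_n(\chi)z^n=\frac1{1-82E(z)}=\frac{82}{1-F_\chi(y)}-81.
\]
By Lagrange inversion,
\[
N_n(\chi)=\frac{82}n\,[y^n]\ \frac{yF_\chi'(y)}{(1-F_\chi(y))^2}\,\varphi_\chi(y)^n.
\]

Let $R=y_*/\varphi_1(y_*)$, $\rho_*=(82(D+1)R)^{-1}$ and $a_n(\chi)=N_n(\chi)R^n$. Then $u_n/\rho_*^n=\int a_n(\chi)\,d\chi$. On the circle $y=y_*e^{it}$ we have $|F_\chi|\le1/81$ by \eqref{eq:crit}. On this circle put
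\[
\Lambda_\chi(t)=\frac{yF'_\chi(y)}{(1-F_\chi(y))^2},\qquad\Phi_\chi(t)=\frac{\varphi_\chi(y)}{\varphi_1(y_*)}.
\]
Since loops have even length, Cauchy's formula gives, for even $n$,
\begin{equation}\label{eq:cauchy}
a_n(\chi)=\frac{82}{\pi n}\int_{-\pi/2}^{\pi/2}\Lambda_\chi(t)\,\Phi_\chi(t)^n\,e^{-int}\,dt.
\end{equation}

\emph{Upper bound.} Write $\delta=\delta(\chi)$. We have $\Phi_\chi(t)=\mathbb E[\sigma e^{it\ell}]$ for a random pair $(\ell,\sigma)$. This pair equals $(0,1)$ with probability $1/\varphi_1(y_*)\ge1/2$, and each $\gamma\in\mathcal P$ gives the value $(|\gamma|,\chi(\operatorname{hol}\gamma))$ the mass $81y_*^{|\gamma|}/\varphi_1(y_*)$. The law of $\ell$ does not depend on $\chi$ and has an exponential tail. Also $\mathbb E\ell=1$ by \eqref{eq:crit}, and $\mathbb P(\sigma=-1)\asymp\delta$.

With an independent copy $(\ell',\sigma')$,
\[
1-|\Phi_\chi(t)|^2=\mathbb E\big[1-\sigma\sigma'\cos(t(\ell-\ell'))\big].
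\]
The atoms at $(0,1)$ and $(2,1)$ show that this is at least $ct^2$ for $|t|\le\pi/2$. It is also at least $1-(\mathbb E\sigma)^2-t^2\operatorname{Var}\ell\ge c\delta-Ct^2$. Combining the two bounds gives $|\Phi_\chi(t)|\le e^{-c(t^2+\delta)}$. By \eqref{eq:cauchy},
\begin{equation}\label{eq:upper}
|a_n(\chi)|\le Cn^{-3/2}e^{-cn\delta}.
\end{equation}

\emph{Lower bound.} For the trivial character, substitute $t=\theta/\sqrt n$ in \eqref{eq:cauchy}. Since $\mathbb E\ell=1$, dominated convergence shows that $n^{3/2}a_n(1)$ has a positive limit along even $n$. We have $|\Phi_\chi-\Phi_1|\le C\delta$, and $|\Lambda_\chi-\Lambda_1|\le C\sqrt\delta$ by Cauchy--Schwarz. So \eqref{eq:cauchy} gives
\[
|a_n(\chi)-a_n(1)|\le C(n\delta+\sqrt\delta)\,n^{-3/2}.
\]
Hence there is $c_0>0$ such that $a_n(\chi)\ge cn^{-3/2}$ for all even $n$ with $n\delta\le c_0$.

To treat larger $n$, consider the functions $f$ on $\widetilde\Gamma$ that satisfy $f(\mathsf zx)=\chi(\mathsf z)f(x)$ for $\mathsf z\in Z$ and are square summable modulo $Z$. The adjacency operator $\mathsf A$ is self-adjoint on this space, and $N_n(\chi)=\langle\mathsf A^nf_0,f_0\rangle$ with $f_0=\chi\mathbf 1_Z$. So $a_n(\chi)$ is log-convex along even $n$. If $0<\delta\le\delta_0:=c_0/8$, choose an even $k$ with $c_0/4\le k\delta\le c_0/2$. By the previous paragraph and \eqref{eq:upper}, $a_{2k}(\chi)/a_k(\chi)\ge c$. Thus for even $n\ge2k$,
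\[
a_n(\chi)\ge a_{2k}(\chi)\Big(\frac{a_{2k}(\chi)}{a_k(\chi)}\Big)^{(n-2k)/k}\ge cn^{-3/2}e^{-Cn\delta}.
\]
Integrating over $\chi$ completes the proof.
\end{proof}

\subsection{Choosing the extension}

\begin{lemma}\label{lem:code}
Let $0<\tau<1$. If $D$ is large enough, the following holds for all small $s>0$ and all integers $0\le d\le s^{-\tau}$. There is a map $\zeta:\cR\to\mathbb F_2^d$ such that $s/8\le\delta(\chi)\le s$ for every nontrivial character $\chi$. It is supported on $\cR_{r(s)}$, where $r(s)\to\infty$ as $s\to0$.
\end{lemma}

\begin{proof}
Choose $\eta>0$ with $\tau(1+2\eta)<1-6\eta$, and take $D$ as in Lemma \ref{lem:weights}. Let $r$ be the largest integer with $D^{-(1+2\eta)r}\ge s$.

For $\mathcal S\subset\cR_r$, let $\mathsf m(\mathcal S)$ be the sum of $y_*^{|\gamma|}$ over the primitive loops for which $n_g(\gamma)$ is odd for some $g\in\mathcal S$. The loops $\gamma_g$ show that $\mathsf m(\cR_r)\ge s$. Adding one word to $\mathcal S$ increases $\mathsf m$ by at most $D^{-(2-\eta)r}\le s/2$. So we can choose $\mathcal S$ with $s/2\le\mathsf m(\mathcal S)\le s$.

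Let $\zeta$ vanish off $\mathcal S$ and take independent uniform values on $\mathcal S$. Then $\delta(\chi)\le s$ for every $\chi$. For $\chi\ne1$ the signs $\chi(\zeta(g))$, $g\in\mathcal S$, are independent and uniform. So $\mathbb E\delta(\chi)=\mathsf m(\mathcal S)/2\ge s/4$. Changing one sign changes $\delta(\chi)$ by at most $D^{-(2-\eta)r}$, and there are at most $D^r$ signs. By the bounded differences inequality \cite{McD},
\[
\mathbb P\big(\delta(\chi)<s/8\big)\le\exp\big(-s^2D^{(3-2\eta)r}/32\big)\le\exp\big(-cD^{(1-6\eta)r}\big).
\]
There are $2^d$ characters, and $d\le CD^{\tau(1+2\eta)r}$. A union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
We may assume that $\phi(0)=1$. For $s>0$ put
\[
N(s)=\inf_{x\ge0}e^{sx}\phi(x).
\]
This function is nondecreasing and at most $1$. By log-convexity, $\phi(x)=\sup_{s>0}N(s)e^{-sx}$ for $x>0$. The lower bound on $\phi$ gives $N(s)\ge c\exp(-s^{-\beta/(1-\beta)})$. Fix $\tau\in(\beta/(1-\beta),1)$, and take $D$ as in Lemma \ref{lem:code}.

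Let $s_1>0$ be small, and put $s_k=32^{1-k}s_1$. Let $m_k=\lceil\log_2(1/N(s_k))\rceil$ for $k\ge1$, and $m_0=0$. Then $d_k=m_k-m_{k-1}$ lies in $[0,s_k^{-\tau}]$. Lemma \ref{lem:code} provides maps $\zeta_k:\cR\to\mathbb F_2^{d_k}$ at the scales $s_k$. Each $g$ lies in the support of only finitely many of them. So they define a map $\zeta$ into $Z=\bigoplus_k\mathbb F_2^{d_k}$.

A character of $Z$ is a sequence $\chi=(\chi_k)$. Let $k$ be the first index with $\chi_k\ne1$. From the definition of $\delta$,
\[
|\delta(\chi)-\delta(\chi_k)|\le\sum_{j>k}\delta(\chi_j)\le s_k/31,\qquad\text{so}\qquad s_k/16\le\delta(\chi)\le2s_k.
\]
In particular, $\sup\delta\le\delta_0$ when $s_1$ is small.

The characters with $\chi_1=\dots=\chi_k=1$ have Haar measure $2^{-m_k}\in[N(s_k)/2,N(s_k)]$. Hence the Haar measure $\mathcal N(s)$ of $\{\delta\le s\}$ satisfies
\[
\tfrac12N(s/2)\le\mathcal N(s)\le C\,N(512s)\qquad(s>0).
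\]
For $x>0$, it follows that
\[
\int e^{-x\delta}\,d\chi\ge\sup_s\mathcal N(s)e^{-sx}\ge\tfrac12\phi(2x).
\]
Since $N(512s)\le e^{sx/2}\phi(x/1024)$, it also follows that
\[
\int e^{-x\delta}\,d\chi=\int_0^\infty xe^{-sx}\mathcal N(s)\,ds\le C\phi(x/1024).
\]
Proposition \ref{prop:transfer} now gives the required bounds with $\rho_*$ in place of $\rho$. As $\phi$ decays subexponentially, these bounds show that $\rho=\rho_*$.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and the corollaries}\label{sec:cons}

\begin{proof}[Proof of Corollary \ref{cor:dich}]
Since $a_{2n}$ is nonincreasing, $n^2a_{2n}\le2S_n$. Theorem \ref{thm:scales} then gives the first statement. If $\inf_mS_m/\sqrt m=0$, it follows that $a_n=o(n^{-3/2})$. Otherwise $S_n\asymp\sqrt n$. In that case, for a large fixed integer $M$ and all $n$,
\[
\sqrt n\le S_{Mn}-S_n\le M^2n^2a_{2n},
\]
so $a_{2n}\asymp n^{-3/2}$.
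\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rv}]
(i) The function $\tilde\phi(x)=\int_0^\infty e^{-t}\phi(x/t)\,dt$ is a mixture of nonincreasing exponentials, so it is nonincreasing and log-convex. The hypothesis $\phi(2x)\succeq\phi(x)$ implies that $\tilde\phi\asymp\phi$, that $\phi$ decays at most polynomially, and that $\phi(Cn)\asymp\phi(cn)\asymp\phi(n)$. Apply Theorem \ref{thm:real} to $\tilde\phi$.

(ii) Suppose that $n^{3/2}\psi(n)$ is almost decreasing. Then it is comparable to its running minimum, to which (i) applies. Conversely, suppose that $a_{2n}\asymp\psi(n)$, where $\psi$ has index $-\alpha$. If $\alpha>3/2$, then $n^{3/2}\psi(n)$ has negative index and is therefore almost decreasing. If $\alpha\le3/2$, then $S_n\asymp n^2\psi(n)$ by Karamata's theorem, and Theorem \ref{thm:scales} gives the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
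The implication (i)$\Rightarrow$(ii) follows from Theorem \ref{thm:scales}, because $S_n$ is increasing.

Assume (ii), and put $f(x)=\inf_ms_m(1+x/\sqrt m)$ for $x\ge0$. This function is concave, nondecreasing and nonnegative, and (ii) gives $f(\sqrt n)\asymp s_n$. By concavity there are $\kappa\ge0$ and a finite measure $\lambda$ on $[1,\infty)$ such that
\[
f(x)=\kappa x+\int\min(x,v)\,\lambda(dv)\qquad(x\ge1).
\]
Let $\phi(t)=\kappa+\int(1+t/v^2)^{-1}\lambda(dv)$. It is positive and nonincreasing, and $\phi(2t)\ge\phi(t)/2$. By Corollary \ref{cor:rv}(i), there is a nonamenable Cayley graph with $a_{2n}\asymp n^{-3/2}\phi(n)$. Uniformly in $v\ge1$,
\[
\sum_{k=1}^nk^{-1/2}(1+k/v^2)^{-1}\asymp\min(\sqrt n,v).
\]
Hence $S_n\asymp f(\sqrt n)\asymp s_n$ on this graph.
\end{proof}

\section{Discussions on the remaining cases}\label{sec:disc}

\subsection{Other transitive graphs}

In Section \ref{sec:scales} the group structure enters through the invariance of kernels and through two changes of root. One is at the end of the proof of Lemma \ref{lem:max}, and the other is in the choice of $I$. Both are instances of the mass-transport principle. So Theorem \ref{thm:scales}, and with it Theorem \ref{thm:main}, also holds for transient unimodular transitive graphs. On a nonunimodular graph a change of root introduces the modular function. We have not proved \eqref{eq:scales} in that case.

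\subsection{Irregular return probabilities}

Theorem \ref{thm:main} classifies the sums $S_n$ without any regularity assumption. For the individual terms $a_{2n}$, Corollary \ref{cor:rv} gives a classification only under regular variation. Two questions remain. Must $n^{3/2}a_{2n}$ itself be almost decreasing on a transient Cayley graph, or can the sequence $a_{2n}$ have long plateaus? Does Theorem \ref{thm:real} hold for every nonincreasing log-convex $\phi$ of subexponential decay?

\begin{thebibliography}{99}

\bibitem{BZ} J. Brieussel and T. Zheng. Speed of random walks, isoperimetry and compression of finitely generated groups. \emph{Ann. of Math.} 193 (2021), 1--105.

\bibitem{CG} E. Candellero and L. A. Gilch. Phase transitions for random walk asymptotics on free products of groups. \emph{Random Structures Algorithms} 40 (2012), 150--181.

\bibitem{Cart} D. I. Cartwright. Some examples of random walks on free products of discrete groups. \emph{Ann. Mat. Pura Appl.} 151 (1988), 1--15.

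\bibitem{Chen} S. Chen. A property concerning the Hadamard powers of inverse $M$-matrices. \emph{Linear Algebra Appl.} 381 (2004), 53--60.

\bibitem{DMS} C. Dellacherie, S. Mart\'inez and J. San Mart\'in. Hadamard functions of inverse $M$-matrices. \emph{SIAM J. Matrix Anal. Appl.} 31 (2009). arXiv:math/0601688.

\bibitem{DPT} M. Dussaule, M. Peign\'e and S. Tapie. Exotic local limit theorems at the phase transition in free products. arXiv:2303.05818.

\bibitem{EZ} A. Erschler and T. Zheng. Isoperimetric inequalities, shapes of F\o lner sets and groups with Shalom's property $H_{\mathrm{FD}}$. \emph{Ann. Inst. Fourier} 70 (2020).

\bibitem{Gou} S. Gou\"ezel. Local limit theorem for symmetric random walks in Gromov-hyperbolic groups. \emph{J. Amer. Math. Soc.} 27 (2014), 893--928.

\bibitem{GL} S. Gou\"ezel and S. P. Lalley. Random walks on co-compact Fuchsian groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013), 129--173.

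\bibitem{Gui} Y. Guivarc'h. Sur la loi des grands nombres et le rayon spectral d'une marche al\'eatoire. \emph{Ast\'erisque} 74 (1980), 47--98.

\bibitem{Hall} P. Hall. Finiteness conditions for soluble groups. \emph{Proc. London Math. Soc.} 4 (1954), 419--436.

\bibitem{McD} C. McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, Cambridge Univ. Press, 1989, 148--188.

\bibitem{Tang} P. Tang. Return probabilities on nonunimodular transitive graphs. arXiv preprint, June 2021.

\bibitem{Woess} W. Woess. \emph{Random Walks on Infinite Graphs and Groups}. Cambridge Univ. Press, 2000.

\end{thebibliography}

\end{document}
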